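\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\d{\,{\rm d}}
\def\var{\varepsilon}
\def\on{{\otimes N}}
\def\m{\mathfrak m}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Quest}{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rk}[Thm]{Remark}

\begin{document}

\title[The full law of Kac's hard sphere gas]
{Entropy and Chaos for Hard Spheres:\\ the Full $N$-particle Law in Kac's Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the joint law of all $N$ velocities in Kac's model of a three dimensional hard sphere gas with the $N$-fold tensor power of the solution of the Boltzmann equation. We prove that the density of the first with respect to the second is bounded in some $L^p$, $p>1$, uniformly in $N$ and in time. The initial density is only required to lie between two Maxwellians whose exponents have ratio less than $3/2$; it need not be smooth or close to equilibrium. The same holds on the Boltzmann sphere. It follows that the strong forms of entropic chaos proposed by Carlen, Carvalho, Le Roux, Loss and Villani are propagated for all time, with the optimal rate for the full law. It also follows that the entropy of the $N$-particle system stays within a bounded distance of $N$ times Boltzmann's entropy, and that these solutions of the Boltzmann equation are Lipschitz stable in relative entropy, uniformly in time.
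\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The origins of the problem}

Kac \cite{Kac} replaced the dynamics of a dilute gas by a random walk on the velocities of $N$ molecules, and asked in what sense the law of this walk factorizes when $N$ is large. His answer, the propagation of chaos, concerns a fixed number of molecules at a time. He also expected the entropy of the walk, divided by $N$, to converge to Boltzmann's entropy. That is a statement about all the molecules at once.

Carlen, Carvalho, Le Roux, Loss and Villani \cite{CCLLV} built a framework for statements of this second kind. They introduced entropic chaos together with two related conditions, and singled out the propagation of these conditions as the next task in Kac's program. They worked with Kac's one dimensional caricature, the eventual target being the three dimensional gas. Here we carry out this task for hard spheres, by means of an estimate that is stronger than an entropy bound.

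\subsection{The Kac walk for hard spheres}

A collision turns two velocities $v,v_*\in\R^3$ into
\[ v'=\frac{v+v_*}2+\frac{|v-v_*|}2\,\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\,\sigma ,\]
where $\sigma$ is drawn from the uniform probability measure ${\rm d}\sigma$ on $S^2$. The {\bf Kac walk} is the Markov process on states $V=(v_1,\dots,v_N)$ with generator
\[ L_N\psi(V)=\frac1N\sum_{i<j}|v_i-v_j|\int\bigl[\psi(V^{ij,\sigma})-\psi(V)\bigr]\d\sigma ,\]
where $V^{ij,\sigma}$ is the state after the collision of $v_i$ and $v_j$. The walk conserves momentum and energy. It is reversible for Lebesgue measure, and also for the uniform probability measure $\sigma^N$ on the Boltzmann sphere $\{\sum v_i=0,\ \sum|v_i|^2=3N/2\}$. We write $e^{tL_N}\mu$ for the law at time $t$ of the walk started from $\mu$, and $P_k\mu$ for the marginal of $\mu$ on $k$ velocities. We always take $N\ge8$.

The corresponding Boltzmann equation is
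\begin{equation}\label{BE}
\partial_tf(v)=\iint|v-v_*|\,\bigl[f(v')f(v_*')-f(v)f(v_*)\bigr]\d\sigma\d v_* ,
\end{equation}
and $f_t$ denotes its unique solution conserving mass, momentum and energy \cite{MW}. A probability density is {\em normalized} if it has mean $0$ and second moment $3/2$. The normalized equilibrium is $M(v)=\pi^{-3/2}e^{-|v|^2}$, and we set $f_\infty=M$.

\subsection{Tensor products and entropic chaos}

We treat two settings together. In the {\em free setting}, $\m$ is Lebesgue measure on $\R^{3N}$. In the {\em conditioned setting}, $\m$ is the multiple of $\sigma^N$ for which $M^\on\m=\sigma^N$. For $0\le t\le\infty$ define the probability measure
\[ \Pi^N_t=\frac1{Z_t^N}\,f_t^\on\,\m .\]
It is the tensor product in the first case, and the conditioned tensor product in the second. With $H(\mu|\nu)=\int\log({\rm d}\mu/{\rm d}\nu)\d\mu$, the three conditions of \cite{CCLLV} on a sequence of symmetric laws $G^N$ read as follows at time $t$:
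\begin{itemize}
\item[$(H)$] $H(G^N|\Pi^N_t)=o(N)$;
\item[$(ii')$] $H(P_kG^N|f_t^{\otimes k})\to0$ for every $k$;
\item[$(iii)$] $N^{-1}H(G^N|\Pi^N_\infty)\to H(f_t|M)$.
\end{itemize}
A chaotic sequence satisfying $(iii)$ is called {\bf entropically chaotic}.

\begin{Quest}\label{q1}
Does the walk propagate these conditions uniformly in time, and at what rate?
\end{Quest}

\begin{Quest}\label{q2}
Let $F^N_t=e^{tL_N}\Pi^N_0$. How far is this law, as a measure on all $N$ velocities, from $\Pi_t^N$?
\end{Quest}

For hard spheres, propagation of chaos is due to Sznitman \cite{Sz}. Mischler and Mouhot \cite{MM} made it uniform in time, with a logarithmic rate in a Wasserstein distance, and they proved that $(iii)$ propagates, without a rate. Norris \cite{Nor} and Heydecker \cite{Hey} obtained polynomial rates in Wasserstein distances, and \cite{BBO} gives a variational derivation of \eqref{BE} from the walk. The relations between the various notions of chaos are studied in \cite{HM,Car}. We know of no published rate for $N^{-1}H(F^N_t|\Pi^N_t)$ in the hard sphere case.

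Such rates are known for mean field diffusions since the work of Jabin and Wang \cite{JW}, and for some jump processes with bounded rates \cite{LLN}. For diffusions there are also results in $\chi^2$ and R\'enyi divergences \cite{HR,Zh}. The closest kinetic results concern the Landau equation \cite{FLW,FW}. In the Coulomb case, Feng and Wang \cite{FW} bound the relative entropy of the full law by $C\exp(Ct\sqrt{\log N})$, and uniformly in time by $CN\exp(-c(\log N)^{1/5})$.

The other problem raised in \cite{CCLLV}, the size of the entropy production constant, has been settled in \cite{Ein,GWX} and plays no role here.

\subsection{The full $N$-particle law}

\begin{Def}[admissible data]\label{adm}
A normalized density $f_0$ is {\bf admissible} if, for some $C<\infty$ and $0<b\le a<\frac32b$,
\[ C^{-1}e^{-a|v|^2}\le f_0(v)\le Ce^{-b|v|^2}\qquad\text{for all }v .\]
\end{Def}

For instance, every normalized finite mixture of Maxwellians is admissible, whatever their temperatures and mean velocities. Our main result answers Question~\ref{q2}.

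\begin{Thm}[uniform $L^p$ bound on the full law]\label{main}
Let $f_0$ be admissible. There are $\alpha>0$ and $C<\infty$, depending only on $f_0$, such that in both settings
\begin{equation}\label{renyi}
\int\left(\frac{{\rm d}F^N_t}{{\rm d}\Pi^N_t}\right)^{1+\alpha}\d\Pi^N_t\le C\qquad\text{for all }N\text{ and all }t\ge0 .
\end{equation}
In particular $H(F^N_t|\Pi^N_t)\le C$, and $F^N_t(A)\le C\,\Pi_t^N(A)^{\alpha/(1+\alpha)}$ for every event $A$.
\end{Thm}

Thus any event involving all the molecules that is rare for independent samples from $f_t$ is also rare for the gas, at all times. Norms of this kind are usually considered useless in Kac's program, because for chaotic data they grow like $C^N$ when measured against equilibrium. Measured against $\Pi^N_t$, they do not grow at all.

The answer to Question~\ref{q1} follows, for arbitrary initial laws.

\begin{Thm}[propagation of $(H)$, $(ii')$ and $(iii)$]\label{stab}
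Let $f_0$ be admissible, let $G^N_0$ be any probability measure, and put $G^N_t=e^{tL_N}G_0^N$ and $\var_N=N^{-1}(1+H(G^N_0|\Pi^N_0))$. Then, in both settings and for all $t\ge0$,
\begin{equation}\label{stab1}
H(G^N_t|\Pi^N_t)\le C\bigl(1+H(G^N_0|\Pi^N_0)\bigr).
\end{equation}
If $G_0^N$ is symmetric and $k\le N/2$, then also
\[ H(P_kG^N_t|f_t^{\otimes k})\le Ck\,\var_N,\qquad
\Bigl|\frac{H(G^N_t|\Pi^N_\infty)}N-H(f_t|M)\Bigr|\le C(\var_N+\sqrt{\var_N}) .\]
The constant $C$ depends only on $f_0$.
\end{Thm}

For tensorized data, Kac's expectation about the entropy holds with a bounded error.

\begin{Thm}[extensivity of the entropy]\label{ext}
Let $f_0$ be admissible. In both settings,
\[ \sup_{N}\ \sup_{t\ge0}\ \bigl|H(F^N_t|\Pi^N_\infty)-N\,H(f_t|M)\bigr|<\infty .\]
\end{Thm}

Kac hoped that the walk would yield theorems about the nonlinear equation. Here is one for which we know of no other proof.

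\begin{Cor}[entropic stability of the Boltzmann equation]\label{nonlin}
Let $f_0$ be admissible. There is a constant $C$ such that $H(g_t|f_t)\le C\,H(g_0|f_0)$ for all $t\ge0$, whenever $g_t$ is the conservative solution of \eqref{BE} issued from a probability density $g_0$ with finite fourth moment.
\end{Cor}

\begin{Rk}[sharpness]
Consider the free setting, and let $s_t^2$ be the variance of $|v|^2$ under $f_t$. The variable $N^{-1/2}\sum(|v_i|^2-3/2)$ is conserved. It is therefore asymptotically $\mathcal N(0,s_0^2)$ under $F^N_t$, whereas it is asymptotically $\mathcal N(0,s_t^2)$ under $\Pi^N_t$. By lower semicontinuity, $H(F^N_t|\Pi^N_t)$ does not tend to $0$ if $s_t\ne s_0$. So the order $O(1)$ is optimal. In the same way, \eqref{renyi} forces $\alpha(s_0^2-s_t^2)<s_t^2$. Mixtures of two Maxwellians make $s_0/s_\infty$ arbitrarily large, so $\alpha$ must depend on $f_0$. Finally, taking $A=\{\sum|v_i|^2>y\}$ and $t\to\infty$ shows that \eqref{renyi} requires $f_0$ to have a Gaussian moment.
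\end{Rk}

\subsection{The tails of the solution}

The obstacle to all of these estimates is the {\bf collision ratio}
\[ \rho_t=\frac{f_t(v')f_t(v_*')}{f_t(v)f_t(v_*)} ,\]
which is unbounded. The known Maxwellian bounds on $f_t$ do not control it well enough, because their upper and lower exponents are unrelated. We need matching bounds. Given $f_0\le Ce^{-b|v|^2}$, put $K_\beta(t)=\int f_te^{\beta|v|^2}\d v$ and
\[ \beta(t)=\sup\{\beta: K_\beta(t)<\infty\},\qquad \beta(\infty)=\sup\{\beta:\sup_tK_\beta(t)<\infty\} .\]
These are inverse tail temperatures, in the spirit of Bobylev \cite{Bob}. Put $\beta^-(t)=\min\{b,\beta(t)\}$, and
\[ \Psi^+_t(x)=\min\{x,\ \beta(\infty)x+t\sqrt x\},\qquad \Psi^-_t(x)=\min\{x,\ \beta^-(\infty)x+t\sqrt x\} .\]

\begin{Thm}[matching tail bounds]\label{tails}
Let $f_0\le Ce^{-b|v|^2}$ be normalized, and let $\var>0$ be small.

(i) Every $t\in(0,\infty)$ has a neighborhood on which, uniformly in $s$,
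\[ c\,e^{-(\beta(t)+\var)|v|^2}\le f_s(v)\le Ce^{-(\beta^-(t)-\var)|v|^2} .\]
The upper bound also holds near $t=0$.

(ii) There is a time $T$ such that, uniformly in $t\ge T$,
\[ c\,e^{-(1+\var)\Psi_t^+(|v|^2)}\le f_t(v)\le Ce^{-(1-\var)\Psi_t^-(|v|^2)} .\]
\end{Thm}

The term $t\sqrt x$ is the cost, for a molecule of energy $x$, of avoiding all collisions up to time $t$. If $f_0$ is bounded with compact support, then $b$ is arbitrary, and $(i)$ shows that $f_s$ is admissible for every $s>0$.

\subsection{Final remarks}

Theorem~\ref{tails} gives $\rho_t\le C(f_t(v)f_t(v_*))^{-\theta}$ with $\theta<1/2$, which is enough for square integrability. We then weight the paths of the walk in such a way that its weighted law is exactly a tensor product. Collisions of fast molecules are paid for by the energy that they remove from the tail. What remains is a sum over pairs with vanishing conditional means, and a stopping time argument reduces its control to a single moment bound under $\Pi^N_t$.

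Several ingredients are borrowed. The comparison with a local equilibrium goes back to Yau \cite{Yau}, and the use of the cancellation in the pair sum is the central idea of \cite{JW}. The weighted identity is of the type found by Hatano and Sasa \cite{HS}. The tail bounds refine the spreading argument of Pulvirenti and Wennberg \cite{PW} and the comparison argument of Gamba, Panferov and Villani \cite{GPV}. Time dependent weights describing the erosion of a heavy tail are used near equilibrium in \cite{LWW}.

The results have limits. The constants are not explicit, and we do not claim that the ratio $3/2$ is optimal. For compactly supported data, Theorem~\ref{stab} applies from any positive time on, but not from time $0$. The proof uses the growth of the collision rate with the speed, so it does not cover Maxwellian molecules or Kac's one dimensional model.

\subsection{Organization of the paper}

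Theorem~\ref{tails} is proved in Section~\ref{sectails}, and is turned into a bound on $\rho_t$ in Section~\ref{secratio}. Section~\ref{secone} compares the walk with the tensor product over one time interval. Section~\ref{secall} chains these comparisons and proves Theorem~\ref{main}. The statements about entropy are proved in Section~\ref{secent}. The appendix contains the local central limit theorem needed in the conditioned setting. Constants $c,C>0$ may change from line to line, and never depend on $N$.

\section{Asymptotics of the tails}\label{sectails}

In this section $f_0$ is normalized and $f_0\le Ce^{-b|v|^2}$. We use three published results.
\begin{itemize}
\item[(F1)] There is $b_0\in(0,b/4]$ such that $f_t\le Ce^{-4b_0|v|^2}$ for all $t\ge0$ \cite{GPV}.
\item[(F2)] For each $t_0>0$ there are $c,a_1>0$ such that $f_t\ge ce^{-a_1|v|^2}$ for all $t\ge t_0$ \cite{PW}.
\item[(F3)] $\|f_t-M\|_{L^1}\le Ce^{-ct}$ for all $t\ge0$ \cite{Mou}.
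\end{itemize}
Write \eqref{BE} as $\partial_tf=Q^+(f,f)-\nu_tf$, where $\nu_t=|\cdot|*f_t$. The bilinear gain term $Q^+$ is symmetric, and is given by Carleman's formula
\begin{equation}\label{carl}
Q^+(g,h)(v)=\frac1\pi\int\frac{g(u)}{|u-v|}\int_{E_{v,u}}h(y)\d S(y)\d u .
\end{equation}
Here $E_{v,u}$ is the plane through $v$ orthogonal to $u-v$, and $(u,y)=(v',v_*')$. In particular,
\begin{equation}\label{23}
|Q^+(g,h)|\le C\|g\|_{L^1}^{2/3}\qquad\text{if }|g|\le C\text{ and }|h|\le Ce^{-b_0|v|^2}.
\end{equation}
We define $f_t(v)$ for every $v$ by Duhamel's formula. It is then $C^1$ in $t$, and (F1) and (F2) hold everywhere. We have $\max\{c,|v|\}\le\nu_t(v)\le|v|+2$, so
\begin{equation}\label{surv}
f_t(v)\ge f_s(v)\,e^{-(t-s)(|v|+2)}\qquad(s\le t).
\end{equation}

One feature of three dimensional hard spheres will be used repeatedly. Let $\Sigma=|v|^2+|v_*|^2$. Since $|v'|^2$ is an affine function of $\sigma$, {\em it is uniformly distributed on an interval centered at $\Sigma/2$, contained in $[0,\Sigma]$ and containing $|v_*|^2$.} Hence $m'=\min\{|v'|^2,|v_*'|^2\}$ satisfies
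\begin{equation}\label{unif}
\int1_{m'\le y}\d\sigma\le2y/\Sigma\qquad(y\ge0).
\end{equation}

\subsection{Upper bounds}

A {\em weight} is a function $W=e^{\phi(|v|^2)}$, where $\phi\ge0$ is concave on $[0,\infty)$ and $\phi'\ge b_0$. Such a $\phi$ is subadditive.

\begin{Lem}[the gain term]\label{gain}
There is a constant $C$, depending only on $b_0$, such that for every weight $W$ and every $g\ge0$,
\[ \|WQ^+(g,g)\|_{L^1}\le C\|Wg\|_{L^1}^2,\qquad \|WQ^+(g,g)\|_{L^\infty}\le C\|Wg\|_{L^1}\|Wg\|_{L^\infty}.\]
\end{Lem}

\begin{proof}
We have $W(v')\le e^{\phi(\Sigma)-b_0m'}\le W(v)W(v_*)e^{-b_0m'}$. By \eqref{unif},
\[ |v-v_*|\int e^{-b_0m'}\d\sigma\le\sqrt{2\Sigma}\,\min\{1,2/(b_0\Sigma)\}\le C ,\]
and the first bound follows.

For the second, exchanging $v'$ and $v_*'$ allows us to restrict \eqref{carl} to $|y-v|\le|u-v|$, at the price of a factor $2$. With $v_*=u+y-v$ we have $W(v)\le W(u)W(y)e^{-b_0|v_*|^2}$. For fixed $u$, the point $v_*$ ranges over a disc of radius $|u-v|$. The integral of $e^{-b_0|v_*|^2}$ over this disc is at most $\pi\min\{|u-v|^2,1/b_0\}\le C|u-v|$, which cancels the singularity.
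\end{proof}

For weights $W_t=e^{\phi_t(|v|^2)}$ that are Lipschitz in $t$, we deduce
\begin{equation}\label{ricc}
\frac{\rm d}{{\rm d}t}\int f_tW_t\le\int(\partial_t\phi_t-|v|)f_tW_t+C\Bigl(\int f_tW_t\Bigr)^2 .
\end{equation}
Whenever we use such inequalities, we first replace $\phi_t(x)$ by $\min\{\phi_t(x),n+b_0x\}$. All quantities are then finite by (F1), the constants do not depend on $n$, and we let $n\to\infty$ at the end. For example, \eqref{ricc} gives, for $\beta\ge b_0$,
\begin{equation}\label{short}
K_\beta(t)\le2K_\beta(s)\qquad\text{if}\quad s\le t\le s+c/K_\beta(s).
\end{equation}

\begin{Lem}[from moments to pointwise bounds]\label{point}
Let $W_t$ be weights on an interval $I$ starting at $t_0$, with $\phi_t(x)\le Cx$ and $\partial_t\phi_t(x)\le(1-\var)\sqrt x$. If $f_{t_0}W_{t_0}$ is bounded and $K=\sup_I\|f_tW_t\|_{L^1}$ is finite, then $X=\sup_I\|f_tW_t\|_{L^\infty}$ is finite.
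\end{Lem}

\begin{proof}
For $|v|\ge R$, Lemma~\ref{gain} gives $\partial_t(fW)\le-\var RfW+CKX$. With $R=2CK/\var$ this yields $fW\le\max\{\|f_{t_0}W_{t_0}\|_{L^\infty},X/2\}$. For $|v|\le R$ we have $fW\le Ce^{CR^2}$. This bounds $X$, independently of the truncation.
\end{proof}

\subsection{Lower bounds}

The next lemma says that mass in a single distant shell produces a lower bound everywhere, with almost the same exponent.

\begin{Lem}[spreading without loss]\label{spread}
Given $t_0,\beta,\var>0$, there is $L$ with the following property. If $s\ge t_0$, $0<\tau\le1$, $r^2\ge L\log(2/\tau)$ and
\[ \int_{r^2\le|v|^2\le r^2+1}f_s\ \ge\ e^{-\beta r^2},\]
then $f_{s+\tau}(v)\ge c\,e^{-(\beta+\var)|v|^2}$ for all $v$, with $c>0$ independent of $s$.
\end{Lem}

\begin{proof}
Let $m(t,x)=\inf_{|v|^2\le x}f_t(v)$. Fix a small $\eta>0$; the constant $L$ will be large in terms of $\eta$.

{\em Step 1: filling a ball.} By (F2) and \eqref{carl}, for $t\ge t_0$,
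\[ Q^+(f_t,f_t)(y)\ge\int k(y,u)f_t(u)\d u,\qquad k(y,u)=\frac{c\,e^{-a_1d(y,u)^2}}{|u-y|},\quad d(y,u)=\frac{|y\cdot(u-y)|}{|u-y|}.\]
Fix $n\ge3$, a point $u_0$ of the shell, and $v$ with $|v|^2\le(1-\eta)r^2$. Choose $u_n$ with $|u_n|=|u_0|$ and $u_n-v\perp v$. Join $u_0$ to $u_n$ by equally spaced points $u_1,\dots,u_{n-1}$ along a great circle, turning through a total angle in $[2\pi,3\pi]$. Then $d(v,u_n)=0$, and
\[ d(u_j,u_{j-1})=\tfrac12|u_j-u_{j-1}|\le 3\pi(r+1)/(2n).\]
Consecutive points of the chain $u_0,\dots,u_n,v$ are at distance at least $c_{n,\eta}r$. So moving $u_1,\dots,u_n$ within unit balls changes each $d$ by at most $C_{n,\eta}$. Iterating Duhamel's formula $n+1$ times through these balls, where $\nu_t\le r+4$, we obtain
\[ f_{s+\tau/2}(v)\ge c_{n,\eta}\,(\tau/r)^{n+1}e^{-r}e^{-Cr^2/n}e^{-\beta r^2},\]
with $C$ independent of $n$. Choosing first $n$ and then $L$ gives
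\begin{equation}\label{seed}
m\bigl(s+\tau/2,(1-\eta)r^2\bigr)\ge e^{-(\beta+\eta)r^2}.
\end{equation}

{\em Step 2: adding energies.} Let $x,\tilde x\ge2$, $|v|^2\le x+\tilde x-2$ and $|v_*|\le1$. Then $|v'|^2$ is uniform on an interval $J=[m_0,\Sigma-m_0]$ with $m_0\le1$. The intersection of $J$ with $[\Sigma-\tilde x,x]$ has length at least $\min\{1,|J|\}$. Hence, with probability at least $1/(x+\tilde x)$, both $|v'|^2\le x$ and $|v_*'|^2\le\tilde x$. Since $\int_{|v_*|\le1}|v-v_*|\d v_*\ge1$,
\begin{equation}\label{super}
Q^+(f_t,f_t)(v)\ge\frac{m(t,x)\,m(t,\tilde x)}{x+\tilde x}\qquad\text{for }|v|^2\le x+\tilde x-2 .
\end{equation}

{\em Step 3: iteration.} Put $y=(1-\eta)r^2-2$, $x_j=2+jy\le jr^2$ and $s_k=s+\tau(1-2^{-k-1})$. We claim that $m(s_k,x_j)\ge e^{-j\gamma_k}$ for $1\le j\le2^k$, where
\[ \gamma_0=(\beta+\eta)r^2,\qquad\gamma_{k+1}=\gamma_k+2^{-k}\bigl[2r+\log(2^{2k+3}r^2/\tau)\bigr].\]
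For $k=0$ this is \eqref{seed}. Assume it for $k$. On $\{|v|^2\le x_j\}$ we have $(s_{k+1}-s_k)\nu_t\le jr2^{-k}$. So for $j\le2^k$, the bound $m(t,x_j)\ge e^{-j(\gamma_k+r2^{-k})}$ holds throughout $[s_k,s_{k+1}]$. For $2^k<j\le2^{k+1}$, write $j=j_1+j_2$ with $j_1,j_2\le2^k$, so that $x_j=x_{j_1}+x_{j_2}-2$. Duhamel's formula and \eqref{super} give
\[ m(s_{k+1},x_j)\ge\frac{\tau2^{-k-2}}{2^{k+1}r^2}\,e^{-j(\gamma_k+2r2^{-k})}\ge e^{-j\gamma_{k+1}} .\]
This proves the claim. For $L$ large, $\gamma_k\le\gamma_0+C(r+\log(2/\tau))\le(\beta+2\eta)r^2$. Letting $k\to\infty$, we find $f_{s+\tau}(v)\ge\exp(-(\beta+2\eta)r^2(1+|v|^2/y))$. It remains to take $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tails}]
By \eqref{surv}, if $\beta'<\beta$ and $K_\beta(t)<\infty$, then $K_{\beta'}$ is bounded on $[0,t]$. By (F1)--(F3), $4b_0\le\beta(t)<\infty$ for $t>0$, and $4b_0\le\beta(\infty)\le1$. It suffices to prove the bounds with a fixed multiple of $\var$ in place of $\var$.

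{\em Proof of (i).} Let $b_0\le\beta'<\beta^-(t)$. By \eqref{short}, $K_{\beta'}$ is bounded on an interval $[0,t']$ with $t'>t$. Lemma~\ref{point} gives the upper bound.

For the lower bound put $\beta=\beta(t)$, and take $L$ from Lemma~\ref{spread} with parameters $t/2,\beta+\var,\var$. We claim that there are $s\in[t/2,t)$ with $t-s\le1$, and $r^2\ge L\log(4/(t-s))$, such that the shell of radius $r$ has $f_s$-mass at least $e^{-(\beta+\var)r^2}$. Suppose not, and take $0<\eta<\min\{\var,1/(2L)\}$. Splitting the integral at $|v|^2=L\log(4/(t-s))$ and summing over shells, we get
\[ K_{\beta+\eta}(s)\le C+\Bigl(\frac4{t-s}\Bigr)^{2\eta L}K_{\beta-\eta}(s)=o\Bigl(\frac1{t-s}\Bigr)\qquad(s\uparrow t).\]
Then \eqref{short} gives $K_{\beta+\eta}(t)<\infty$, contradicting the definition of $\beta(t)$. So the claim holds. Lemma~\ref{spread} with $\tau=(t-s)/2$ gives the lower bound at a time before $t$, and \eqref{surv} extends it to a neighborhood of $t$.

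{\em Proof of (ii).} Let $K_*=\int Me^{(1-\var)|v|^2}$, and for $t\ge T$ put
\[ \phi_t(x)=(1-\var)\min\{x,\ \beta^-(\infty)x+(t-T)\sqrt x\},\qquad K(t)=\int f_te^{\phi_t}.\]
Given $R$, we choose $T$ so that $K(T)\le2K_*$ and $\int_{|v|\le R}f_te^{(1-\var)|v|^2}\le2K_*$ for $t\ge T$. This is possible by (F3) and uniform integrability, since $(1-\var)\beta^-(\infty)<\beta(\infty)$. By \eqref{ricc},
\[ K'\le-\var R\,(K-2K_*)+CK^2 .\]
If $R>9CK_*/\var$, the right side is negative when $K=3K_*$. Hence $K\le3K_*$ on $[T,\infty)$. We apply Lemma~\ref{point}, first on $[0,T]$ with the constant weight $e^{\phi_T}$, and then on $[T,\infty)$. This gives $f_t\le Ce^{-\phi_t}$. Since $T\sqrt x\le\var\beta^-(\infty)x+C$, the upper bound follows.

For the lower bound, $M$ gives mass at least $2e^{-(1+\var)r^2}$ to the shell of radius $r$ when $r$ is large. Fix such an $r$. By (F3) and Lemma~\ref{spread} with $\tau=1$, we have $f_t\ge ce^{-(1+2\var)|v|^2}$ for all large $t$.

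Next, $K_{\beta(\infty)+\var}$ is unbounded on $[1,\infty)$, for otherwise $K_{\beta(\infty)+\var/2}$ would be bounded on $[0,\infty)$. So there are arbitrarily distant shells which, at some time $s\ge1$, have mass at least $e^{-(\beta(\infty)+2\var)r^2}$. Lemma~\ref{spread} and \eqref{surv} give, for all large $t$,
\[ f_t(v)\ge c\,e^{-(\beta(\infty)+3\var)|v|^2-t|v|-2t}.\]
We use this second bound only where $\Psi_t^+(|v|^2)<|v|^2$. There $t<|v|$, so $2t\le\var|v|^2+C$. As $\Psi^+_t(x)\ge\beta(\infty)x$, the two bounds together prove $(ii)$.
\end{proof}

\section{Control of the collision ratio}\label{secratio}

From now on $f_0$ is admissible, and $u_t=\log(M/f_t)$. The next proposition contains everything about $f_t$ that the proof of Theorem~\ref{main} uses.

\begin{Prop}[the collision ratio]\label{ratio}
There are $\theta<1/2$, positive constants $a_0,c_1,\lambda_0$, and concave functions $\phi_t$ with $\phi_t(0)=0$ and $b_0\le\phi_t'\le a_0$, such that for all $t\ge0$,
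\begin{gather}
c\,e^{-a_0|v|^2}\le f_t(v)\le Ce^{-\phi_t(|v|^2)},\label{Ha}\\
|v-v_*|\,|\rho_t-1|\le Ce^{-c_1t}\,e^{\theta[\phi_t(|v|^2)+\phi_t(|v_*|^2)]},\label{Hb}\\
\int(f_t+M)\bigl(e^{\lambda_0|u_t|}-1\bigr)\d v\le Ce^{-ct}.\label{Hc}
\end{gather}
Moreover, $[0,\infty)$ is a finite union of intervals $[t_i,t_{i+1})$ on each of which $\phi_t(x)$ is continuous and nondecreasing in $t$.
\end{Prop}

\begin{proof}
By \eqref{surv}, $\beta(t)\le a$, so $\beta(t)/\beta^-(t)\le a/b$ for $0\le t\le\infty$. Put
\[ \theta_0=\max\{a/b-1,\ 1-2^{-1/2}\}<1/2 ,\]
and fix $\theta_0<\theta_1<\theta<1/2$. We first obtain \eqref{Ha} together with
\begin{equation}\label{Hb0}
\rho_t\le Ce^{\theta_1[\phi_t(|v|^2)+\phi_t(|v_*|^2)]}.
\end{equation}

We claim that
\begin{equation}\label{conc}
\Psi^+_t(x)-\theta_0\Psi^-_t(x)\le\min\{x,\ \beta^-(\infty)x+2^{-1/2}t\sqrt x\}.
\end{equation}
The bound by $x$ is clear. If $\Psi_t^-(x)=x$, the left side is $(1-\theta_0)x\le(1-\theta_0)(\beta^-(\infty)x+t\sqrt x)$. Otherwise it is at most $(\beta(\infty)-\theta_0\beta^-(\infty))x+(1-\theta_0)t\sqrt x$. In both cases \eqref{conc} follows. Since $\sqrt x+\sqrt{x_*}\le\sqrt{2(x+x_*)}$, adding two copies of \eqref{conc} gives
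\[ \Psi^+_t(x)+\Psi^+_t(x_*)-\Psi^-_t(x+x_*)\le\theta_0\bigl[\Psi^-_t(x)+\Psi^-_t(x_*)\bigr].\]
For $t\ge T$ take $\phi_t=(1-\var)\Psi^-_t$, as in Theorem~\ref{tails}$(ii)$. By subadditivity, $f_t(v')f_t(v_*')\le Ce^{-\phi_t(\Sigma)}$. Since $\Psi_t^+\le\frac32\Psi_t^-$, we obtain \eqref{Hb0} if $\var$ is small enough.

For $t\le T$ we use Theorem~\ref{tails}$(i)$, with \eqref{surv} for the lower bound near $t=0$. By compactness, $[0,T]$ splits into finitely many intervals on each of which $ce^{-a'|v|^2}\le f_t\le Ce^{-b'|v|^2}$ with $a'\le(1+\theta_1)b'$. On such an interval take $\phi_t(x)=b'x$. Then \eqref{Ha} and \eqref{Hb0} are immediate.

To gain the decay in time, note that $g=f_t-M$ satisfies
\[ \partial_tg+\nu_tg=Q^+(g,f_t+M)-M\,(|\cdot|*g).\]
By \eqref{23}, (F1) and (F3), the right side is $O(e^{-ct})$ uniformly in $v$. As $\nu_t\ge c$, we get $\|f_t-M\|_{L^\infty}\le Ce^{-2c_2t}$ for some $c_2>0$. Therefore $|u_t|\le Ce^{-c_2t}$ on $\{|v|^2\le c_2t\}$. This gives \eqref{Hb} when $\Sigma\le c_2t$. When $\Sigma>c_2t$, \eqref{Hb} follows from \eqref{Hb0}, because the spare factor $e^{(\theta-\theta_1)b_0\Sigma}$ absorbs $|v-v_*|e^{c_1t}$ for small $c_1$. The same splitting proves \eqref{Hc}, since $|u_t|\le C(1+|v|^2)$ by \eqref{Ha}.
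\end{proof}

\section{Comparison over one time interval}\label{secone}

We drop the superscript $N$. The conditioned setting enters only through the following bounds, which are trivial in the free setting and are proved in the appendix:
\begin{equation}\label{cond}
c\le Z_t\le C,\qquad P_k\Pi_t\le Cf_t^{\otimes k}\qquad(k\le3N/4,\ \ 0\le t\le\infty).
\end{equation}

\begin{Lem}[sums under the tensor product]\label{sums}
(i) For every function $y\ge0$ on $\R^3$,
\[ \int e^{\frac14\sum_iy(v_i)}\d\Pi_t\le C\Bigl(\int e^yf_t\Bigr)^N .\]
(ii) Let $\Phi^0$ be symmetric, with $\int\Phi^0(v,v_*)f_t(v_*)\d v_*=0$ and $\Phi^0(v,v_*)^2\le W(v)W(v_*)$. Then for $p\ge2$,
\[ \Bigl\|\sum_{i<j}\Phi^0(v_i,v_j)\Bigr\|_{L^p(\Pi_t)}\le Cp\,\Bigl\|\sum_iW(v_i)\Bigr\|_{L^p(f_t^\on)} .\]
\end{Lem}

\begin{proof}
Divide the indices into four groups of size at most $\lceil N/4\rceil$. By \eqref{cond}, the joint law of any two groups is at most $C$ times the product law. Part $(i)$ follows by H\"older's inequality.

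For $(ii)$, it now suffices to treat independent variables and a sum over an arbitrary set of pairs. We use the standard decoupling argument \cite{dG}. The sum is twice the average, over all subsets $J$ of indices, of the sum restricted to pairs with $i\in J$ and $j\notin J$. For independent centered vectors in a Hilbert space, symmetrization and the Khintchine--Kahane inequality give
\[ \Bigl\|\sum Y_i\Bigr\|_p\le2\sqrt p\,\Bigl\|\Bigl(\sum|Y_i|^2\Bigr)^{1/2}\Bigr\|_p .\]
Apply this first in the variables $i\in J$, and then, with values in $\ell^2(J)$, in the variables $j\notin J$. The restricted sum has norm at most $4p\,\|(\sum_{i,j}W(v_i)W(v_j))^{1/2}\|_p$, as required.
\end{proof}

Fix $\eta\in(0,1/4]$ with $2\theta(1+2\eta)^2\le1-\eta$. For $\delta\in(0,1)$ put
\[ \ell=\log(1/\delta),\qquad\omega(t)=e^{-c_1t}+\ell^{-3/2}.\]
One may think of $\delta$ as the fraction of the molecules that take part in the deviation under study.

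\begin{Prop}[one interval]\label{one}
There are constants $\delta_0,\var_0,c,C$, depending only on $f_0$, with the following property. Let $\delta\le\delta_0$, and let $I=[t_0,t_1]$ and $D>0$ satisfy
\begin{equation}\label{window}
\int_I\omega\le\var_0,\qquad(1+\eta)\ell\le\phi_t(D)\le(1+2\eta)\ell\quad\text{for }t_0\le t<t_1 .
\end{equation}
Let $p\ge2$ satisfy $N\delta^{1+\eta/8}\le p\le N\delta$. Then for $t\in I$ and all measurable $0\le\psi\le1$,
\[ \int\psi\d\bigl(e^{(t-t_0)L_N}\Pi_{t_0}\bigr)\le Ce^{-cp}+Ce^{2p}\int\psi\d\Pi_t .\]
\end{Prop}

\begin{proof}
It is convenient to shift the energies. In this proof,
\[ \mathsf e=1+|v|^2,\qquad\Sigma=\mathsf e+\mathsf e_*,\qquad m=\min\{\mathsf e,\mathsf e_*\},\qquad m'=\min\{\mathsf e',\mathsf e_*'\},\qquad\bar m=\min\{m,D\}.\]
Then \eqref{unif} remains true. So do \eqref{Hb} and the upper bound in \eqref{Ha}, with $\phi_t(\mathsf e)$ in place of $\phi_t(|v|^2)$. Also $|u_t|\le C_1\mathsf e$ and $\ell/a_0\le D\le2\ell/b_0$. For a function $y$ of one velocity, write $\Delta y=y(v')+y(v_*')-y(v)-y(v_*)$. Thus $\rho_t=e^{-\Delta u_t}$.

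Let $\zeta(x)$ equal $1$ for $x\le(1+\eta)D$, equal $0$ for $x\ge(1+2\eta)D$, and be affine in between. Let $\chi(x)=(x-D)_+$. With $\xi=\eta/12$, define
\[ W(\mathsf e)=e^{(1-\xi)\min\{\phi_t(\mathsf e),\ell\}},\qquad w(\mathsf e)=\min\bigl\{1,\ e^{(1-3\xi)[\phi_t(\mathsf e)-(1+\eta)\ell]}\bigr\},\]
\[ X_t=\frac1N\sum_iW(\mathsf e_i),\qquad S_t=\sum_i(\mathsf e_i+D)\,w(\mathsf e_i).\]
We have $1\le W\le1/\delta$ and $\int f_tW\le C$. Since $w=1$ for $\mathsf e\ge D$, we have $\sum\chi(\mathsf e_i)\le S_t$. By subadditivity,
\begin{equation}\label{partner}
\phi_t(\mathsf e_*)\ge(1+\eta)\ell-\phi_t(\mathsf e)\qquad\text{whenever }\Sigma>D .
\end{equation}

\smallskip\noindent{\em Step 1: a weighted identity.} Let $\Lambda=8C_1/\eta^2$. We replace $f_t$ at high energies by a colder function:
\[ g_t=M\exp\bigl(-\zeta(\mathsf e)u_t-\Lambda\chi(\mathsf e)\bigr).\]
Since $|(1-\zeta)u_t|\le\Lambda\chi$, we have $e^{-2\Lambda\chi}f_t\le g_t\le f_t$. Attach to each collision the cost
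\[ \kappa=\Delta(\zeta u_t)-\zeta(\Sigma)\Delta u_t+\Lambda\Delta\chi ,\]
and to each state the potential
\[ U_t(V)=\frac1N\sum_{i<j}|v_i-v_j|\int\bigl(\rho_t^{\zeta(\Sigma)}-1\bigr)\d\sigma-\sum_i\zeta(\mathsf e_i)\,\partial_t\log f_t(v_i),\]
where $\rho_t$ and $\Sigma$ refer to the pair $(v_i,v_j)$. Along the walk $(V_t)$, let
\[ A_t=\int_{t_0}^tU_s(V_s)\d s+\sum_{\text{collisions in }(t_0,t]}\kappa .\]
Reversing a collision changes the sign of $\kappa$. Hence, by reversibility, the density $G$ with respect to $\m$ of the law of $V_t$ weighted by $e^{-A_t}$ solves
\[ \partial_tG(V)=\frac1N\sum_{i<j}|v_i-v_j|\int\bigl[G(V^{ij,\sigma})e^{\kappa}-G(V)\bigr]\d\sigma-U_t(V)G(V).\]
The function $G=g_t^\on$ satisfies $G(V^{ij,\sigma})e^\kappa=G(V)\rho_t^{\zeta(\Sigma)}$, and so it solves this equation. Solutions are unique, because the sets of bounded energy are invariant and the coefficients are bounded on them.

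From now on the walk starts from $\Pi_{t_0}$. By \eqref{cond}, $\Pi_{t_0}\le Ce^{2\Lambda S_{t_0}}g_{t_0}^\on\m$ and $g_t^\on\m\le C\Pi_t$. Therefore, for every $\psi\ge0$,
\begin{equation}\label{FK}
\E\bigl[\psi(V_t)\,e^{-2\Lambda S_{t_0}(V_{t_0})-A_t}\bigr]\le C\int\psi\d\Pi_t .
\end{equation}

\smallskip\noindent{\em Step 2: the cost of the collisions.} If $\Sigma\le D$, then $\kappa=0$. Let $\Sigma>D$, and put $d(m)=\min\{m,D,\Sigma-D\}$. Then $\chi(\mathsf e)+\chi(\mathsf e_*)=\chi(\Sigma)-d(m)$, so $\Delta\chi=d(m)-d(m')$.

The rest of $\kappa$ vanishes unless $\Sigma>(1+\eta)D$, in which case $d(m)\ge\eta\bar m$, and likewise for $m'$. It is a sum of four terms $\pm(\zeta(x)-\zeta(\Sigma))u_t$, one for each of the energies $x=\mathsf e,\mathsf e_*,\mathsf e',\mathsf e_*'$. Each term is at most
\[ C_1x\,\min\Bigl\{1,\frac{\Sigma-x}{\eta D}\Bigr\}1_{x\le2D}\le\frac{2C_1}\eta\min\{x,\Sigma-x,D\}\]
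in absolute value. Their sum is thus at most $\frac\Lambda2(d(m)+d(m'))$, and
\[ \kappa\le\tfrac\Lambda2\bigl(3d(m)-d(m')\bigr)\le\tfrac32\Lambda\bar m .\]
Suppose that $\kappa>0$. If $\Sigma\le(1+\eta)D$, then $\kappa=\Lambda\Delta\chi$, so $m'<m$. Otherwise $\min\{m',\eta D\}<3m$. In either case, $m'<3m$ or $m>\eta D/3$. By \eqref{unif},
\[ \int1_{\kappa>0}\d\sigma\le C\bar m/D .\]
So a collision involving a fast molecule rarely has positive cost.

Say $\mathsf e\ge\mathsf e_*$. Then $\mathsf e>D/2$, and $|v-v_*|\le2\sqrt{\mathsf e}\le C\mathsf e/\sqrt D$. Choose $\lambda=\xi b_0/(3\Lambda)$, and put $y=\min\{\phi_t(\mathsf e_*),\ell\}$. Since $b_0\bar m\le\phi_t(\bar m)\le2y$,
\[ \bar m\,e^{\frac32\lambda\Lambda\bar m}\le Ce^{2\xi y}=C\,W(\mathsf e_*)\,e^{-(1-3\xi)y}.\]
By concavity, $\phi_t(\mathsf e)\ge\phi_t(D)/2\ge\eta\ell$. Together with \eqref{partner} this gives $y\ge(1+\eta)\ell-\phi_t(\mathsf e)$, so the last exponential is at most $w(\mathsf e)$. We conclude that
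\[ |v-v_*|\int(e^{\lambda\kappa_+}-1)\d\sigma\le CD^{-3/2}\,\mathsf e\,w(\mathsf e)\,W(\mathsf e_*).\]
Summing over the pairs,
\begin{equation}\label{comp}
\mathcal C_t(V):=\frac1N\sum_{i<j}|v_i-v_j|\int(e^{\lambda\kappa_+}-1)\d\sigma\le CD^{-3/2}X_tS_t .
\end{equation}

\smallskip\noindent{\em Step 3: the potential.} Define
\[ \Phi(v,v_*)=\zeta(\Sigma)|v-v_*|\int(\rho_t-1)\d\sigma,\qquad\Phi_1(v)=\int\Phi(v,v_*)f_t(v_*)\d v_* ,\]
and $\Phi^0=\Phi-\Phi_1(v)-\Phi_1(v_*)$. Exchanging the velocities before and after the collision shows that $\int\Phi_1f_t=0$. So $\Phi^0$ has vanishing conditional means.

If $\zeta(\Sigma)\neq0$, then $\phi_t(\mathsf e)\le(1+2\eta)^2\ell$. By the choice of $\eta$, this implies $e^{2\theta\phi_t(\mathsf e)}\le W(\mathsf e)$, and the same holds for $\mathsf e_*$. Hence \eqref{Hb} gives
\begin{equation}\label{phi0}
|\Phi_1|\le Ce^{-c_1t}\sqrt{W(\mathsf e)},\qquad|\Phi^0|\le Ce^{-c_1t}\sqrt{W(\mathsf e)W(\mathsf e_*)} .
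\end{equation}
Next, by the Boltzmann equation and the monotonicity of $\zeta$,
\begin{align*}
\Phi_1(v)-\zeta(\mathsf e)\,\partial_t\log f_t(v)&=\iint\bigl(\zeta(\mathsf e)-\zeta(\Sigma)\bigr)|v-v_*|(1-\rho_t)f_t(v_*)\d\sigma\d v_*\\
&\le\frac{1_{\mathsf e\le2D}}{\eta D}\int_{\Sigma>D}\mathsf e_*|v-v_*|\,f_t(v_*)\d v_*\ \le\ CD^{-1/2}w(\mathsf e).
\end{align*}
The last step uses $|v-v_*|\le C\sqrt{D\mathsf e_*}$, and $f_t(v_*)\le Ce^{-3\xi\phi_t(\mathsf e_*)}w(\mathsf e)$, which follows from \eqref{partner}. Finally $\rho^\zeta-1\le\zeta(\rho-1)$, so
\[ U_t\le\frac1N\sum_{i<j}\Phi^0(v_i,v_j)-\frac1N\sum_i\Phi_1(v_i)+CD^{-3/2}S_t .\]
Together with \eqref{comp}, this yields
\begin{equation}\label{R}
U_t+\frac{\mathcal C_t}\lambda\le R_t:=\frac1N\Bigl|\sum_{i<j}\Phi^0(v_i,v_j)\Bigr|+Ce^{-c_1t}X_t+C\ell^{-3/2}X_tS_t .
\end{equation}

\smallskip\noindent{\em Step 4: moments under $\Pi_t$.} Since $\delta W\le1$, we have $\int e^{\delta W}f_t\le1+C\delta$. By Lemma~\ref{sums}$(i)$, $\int e^{N\delta X_t/4}\d\Pi_t\le Ce^{CN\delta}$. As $p\le N\delta$, it follows that $\|X_t\|_{L^{2p}}\le C$. This holds under $\Pi_t$ and also under $f_t^\on$.

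Let $y=(\mathsf e+D)w(\mathsf e)$. We have $f_tw\le C\delta^{1+\eta/2}e^{-3\xi\phi_t(\mathsf e)}$, because $(1-3\xi)(1+\eta)\ge1+\eta/2$. Since $D\le2\ell/b_0$, for a small fixed $c_3>0$ we get
\[ \int(e^{4c_3y}-1)f_t\le C\int(\mathsf e+D)e^{4c_3(\mathsf e+D)}wf_t\le C\delta^{1+\eta/4}.\]
By Lemma~\ref{sums}$(i)$ and the lower bound on $p$, we have $\int e^{c_3S_t}\d\Pi_t\le C\exp(Cp\,\delta^{\eta/8})$. For $\delta_0$ small, this implies
\begin{equation}\label{S}
\|S_t\|_{L^{2p}(\Pi_t)}\le Cp,\qquad\Pi_t(2\Lambda S_t>p/2)\le Ce^{-cp}.
\end{equation}
By \eqref{phi0} and Lemma~\ref{sums}$(ii)$, the first term of $R_t$ has $L^p(\Pi_t)$ norm at most $Cpe^{-c_1t}$. Altogether,
\begin{equation}\label{Rp}
\|R_t\|_{L^p(\Pi_t)}\le C_2\,p\,\omega(t).
\end{equation}
We set $\var_0=e^{-3}/C_2$.

\smallskip\noindent{\em Step 5: stopping.} Let $\mathcal M_t=\lambda\sum\kappa_+-\int_{t_0}^t\mathcal C_s(V_s)\d s$, the sum running over the collisions in $(t_0,t]$. Then $e^{\mathcal M_t}$ is a nonnegative local martingale starting at $1$. By the maximal inequality and \eqref{S}, the event
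\[ \Omega=\bigl\{2\Lambda S_{t_0}(V_{t_0})\le p/2,\ \ \sup\nolimits_I\mathcal M_t\le\lambda p/2\bigr\}\]
satisfies $\P(\Omega^c)\le Ce^{-cp}$.

Let $\tau$ be the first time at which $\int_{t_0}^tR_s(V_s)\d s$ reaches $p$, with $\tau=\infty$ if this does not happen in $I$. On $\Omega\cap\{\tau\ge t\}$, \eqref{R} gives $2\Lambda S_{t_0}(V_{t_0})+A_t\le2p$. So \eqref{FK} implies, for every $\psi\ge0$,
\begin{equation}\label{stopped}
\E\bigl[\psi(V_t);\ \Omega,\ \tau\ge t\bigr]\le Ce^{2p}\int\psi\d\Pi_t .
\end{equation}
This inequality also controls the stopping time. On $\{\tau\le t_1\}$ we have $p=\int_{t_0}^\tau R_t(V_t)\d t$. Apply H\"older's inequality in time, then \eqref{stopped} with $\psi=R_t^p$, and then \eqref{Rp}:
\begin{align*}
p^p\,\P(\Omega,\ \tau\le t_1)&\le\Bigl(\int_I\omega\Bigr)^{p-1}\int_I\omega(t)^{1-p}\,\E\bigl[R_t(V_t)^p;\ \Omega,\ \tau\ge t\bigr]\d t\\
&\le Ce^{2p}(C_2\,p\,\var_0)^p=Cp^pe^{-p}.
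\end{align*}
Thus $\P(\Omega,\tau\le t_1)\le Ce^{-p}$. Adding the two exceptional probabilities to \eqref{stopped} proves the proposition.
\end{proof}

\section{Uniformity in time}\label{secall}

The number of intervals needed to reach equilibrium does not depend on $\delta$. This is why no constant is lost in the long run.

\begin{proof}[Proof of Theorem~\ref{main}]
We show that for every $p\ge2$, every $t\ge0$ and every event $A$,
\begin{equation}\label{goal}
F_t(A)\le Ce^{-cp}+Ce^{Cp}\,\Pi_t(A).
\end{equation}

Suppose first that $p\le\delta_1N$, where $\delta_1$ is a small constant. Define $\delta$ by $p=N\delta^{1+\eta/8}$. For two probability measures, write $\mu\prec\mu'$ if
\[ \int\psi\d\mu\le Ce^{-cq}+Ce^{2q}\int\psi\d\mu'\qquad\text{for all }0\le\psi\le1\text{ and all }q\in[p,N\delta].\]
This relation is preserved when $e^{tL_N}$ is applied to both sides.

Choose $T=C\ell$ so that the left side of \eqref{Hc} is at most $\delta^2$ for $t\ge T$. Then $\int_0^T\omega\le C$. Define $D_t$ by $\phi_t(D_t)=(1+\eta)\ell$. The ratio $D_t/\ell$ stays between two positive constants. It is continuous and nonincreasing on each of the finitely many intervals of Proposition~\ref{ratio}. So we can cut $[0,T]$ into at most $n$ intervals $[t_j,t_{j+1}]$, {\em with $n$ independent of $\delta$}, such that
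\[ \int_{t_j}^{t_{j+1}}\omega\le\var_0,\qquad 1\le\frac{D_{t_j}}{D_t}\le\frac{1+2\eta}{1+\eta}\quad\text{for }t_j\le t<t_{j+1}.\]
By concavity, \eqref{window} holds with $D=D_{t_j}$. Proposition~\ref{one} gives $e^{(t-t_j)L_N}\Pi_{t_j}\prec\Pi_t$ for $t\in[t_j,t_{j+1}]$.

For $t\ge T$, \eqref{Hc} and Lemma~\ref{sums}$(i)$ show that the event $\{\sum_i|u_t(v_i)|>q\}$ has probability at most $Ce^{N\delta^2-\lambda_0q/4}$, under both $\Pi_t$ and $\Pi_\infty$. For $q\ge p$ and small $\delta$, this is at most $Ce^{-cq}$. Off this event, the densities of the two measures differ by a factor of at most $Ce^q$. Hence $\Pi_T\prec\Pi_\infty$ and $\Pi_\infty\prec\Pi_t$, while $\Pi_\infty$ is invariant.

For every $t\ge0$, the measure $F_t=e^{tL_N}\Pi_0$ is therefore linked to $\Pi_t$ by a chain of at most $n+2$ relations $\prec$. Use them in turn with $q_k=K^kp$, where $K=1+4/c$ and $k=0,1,\dots$. These values are allowed if $\delta^{-\eta/8}\ge K^{n+2}$, which holds when $\delta_1$ is small. Since $cq_k\ge cp+2\sum_{j<k}q_j$, each accumulated error term is at most $Ce^{-cp}$. This proves \eqref{goal}.

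Now let $p>\delta_1N$. The measure $e^{-b\sum|v_i|^2}\m$ is invariant. So the upper bound on $f_0$ and the lower bound in \eqref{Ha} give
\[ h:=\frac{{\rm d}F_t}{{\rm d}\Pi_t}\le C^N\exp\Bigl(a_0\sum|v_i|^2\Bigr).\]
The total energy has the same law at time $t$ as at time $0$. It therefore exceeds $Cp$ with probability at most $e^{-p}$, if $C$ is large. This gives \eqref{goal} again.

Finally, apply \eqref{goal} to $A=\{h>2Ce^{Cp}\}$. The last term of \eqref{goal} is then at most $F_t(A)/2$, so $F_t(h>2Ce^{Cp})\le2Ce^{-cp}$ for all $p\ge2$. Hence $\int h^{1+\alpha}\d\Pi_t=\int h^\alpha\d F_t\le C$ for some $\alpha>0$. The other two assertions follow from the inequalities of Jensen and H\"older.
\end{proof}

\section{From the full law to the macroscopic entropy}\label{secent}

We use the entropy inequality $\int y\d\mu\le H(\mu|\nu)+\log\int e^y\d\nu$. We also use the following identity, valid for symmetric $G$:
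\begin{equation}\label{split}
H(G|\Pi_\infty)-NH(f_t|M)=H(G|\Pi_t)-N\int u_t\,(P_1G-f_t)-\log Z_t .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{stab}]
A Markov semigroup decreases relative entropy, so $H(G_t|F_t)\le H(G_0|\Pi_0)$. With $h={\rm d}F_t/{\rm d}\Pi_t$,
\[ H(G_t|\Pi_t)=H(G_t|F_t)+\int\log h\d G_t\le\Bigl(1+\frac1\alpha\Bigr)H(G_t|F_t)+\frac1\alpha\log\int h^\alpha\d F_t .\]
Theorem~\ref{main} now gives \eqref{stab1}.

Let $n=\lceil N/2\rceil$. Superadditivity of the entropy relative to a product measure, followed by \eqref{cond}, gives
\[ \lfloor n/k\rfloor\,H(P_kG_t|f_t^{\otimes k})\le H(P_nG_t|f_t^{\otimes n})\le H(P_nG_t|P_n\Pi_t)+C\le H(G_t|\Pi_t)+C .\]
This is the bound on the marginals.

Since $|u_t|\le C(1+|v|^2)$, the entropy inequality gives, for all small $\lambda>0$,
\[ \Bigl|\int u_t\,(P_1G_t-f_t)\Bigr|\le\frac{H(P_1G_t|f_t)}\lambda+C\lambda .\]
Optimizing in $\lambda$ and inserting the result in \eqref{split} completes the proof.
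\end{proof}

\begin{proof}[Proof of Corollary~\ref{nonlin}]
In the free setting take $G_0=g_0^\on$. Theorem~\ref{stab} gives $H(P_1G_t|f_t)\le C(N^{-1}+H(g_0|f_0))$. By Sznitman's theorem \cite{Sz}, $P_1G_t$ converges weakly to $g_t$ as $N\to\infty$. The relative entropy is lower semicontinuous, and the corollary follows.
\end{proof}

For Theorem~\ref{ext} we need one more published result. Let $\mathsf e=1+|v|^2$ and $\|g\|_{(k)}=\int|g|\,\mathsf e^{k/2}$. For a symmetric function $G$ of two velocities, put
\[ \mathcal Q(G)(v)=\iint|v-v_*|\,[G(v',v_*')-G(v,v_*)]\d\sigma\d v_* .\]
This function has zero mass, momentum and energy, and
\[ \|\mathcal Q(G)\|_{(k)}\le C\iint|G|\,(\mathsf e\,\mathsf e_*)^{(k+1)/2}.\]
Let $\mathcal Lg=\mathcal Q(g\otimes M+M\otimes g)$. Gualdani, Mischler and Mouhot \cite[Theorem 4.2]{GMM} proved that
\begin{equation}\label{gmm}
\|e^{t\mathcal L}g\|_{(3)}\le Ce^{-ct}\|g\|_{(3)}\quad\text{if $g$ has zero mass, momentum and energy.}
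\end{equation}

\begin{proof}[Proof of Theorem~\ref{ext}]
Let $y_t=P_1F_t-f_t$. By \eqref{split} and Theorem~\ref{main}, it suffices to show that $\|y_t\|_{(4)}\le C/N$. At $t=0$ this is trivial in the free setting, and it is \eqref{first} in the conditioned one. Also $y_0$ has zero mass, momentum and energy.

Write $P_2F_t=f_t\otimes f_t+y_t\otimes f_t+f_t\otimes y_t+E_t$, so that both marginals of $E_t$ vanish. Let $\Phi$ be symmetric with $|\Phi|\le(\mathsf e\,\mathsf e_*)^{5/2}$, and let $\Phi^0$ be its projection on the functions with vanishing conditional means under $f_t$. Apply H\"older's inequality with Theorem~\ref{main}, and then Lemma~\ref{sums}$(ii)$ with $W=C\mathsf e^5$ and a fixed exponent. This gives
\[ \iint\Phi\,E_t=\binom N2^{-1}\int\sum_{i<j}\Phi^0(v_i,v_j)\d F_t\le\frac CN .\]
The moments of $P_2F_t$ are bounded, again by Theorem~\ref{main}. Since $\partial_tP_1F_t=(1-N^{-1})\mathcal Q(P_2F_t)$, we obtain
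\[ \partial_ty_t=\mathcal Q(y_t\otimes f_t+f_t\otimes y_t)+r_t,\qquad r_t=\mathcal Q(E_t-N^{-1}P_2F_t),\qquad\|r_t\|_{(4)}\le C/N .\]

The uniform distribution of $\mathsf e'$ gives $\int(\mathsf e'^2+\mathsf e_*'^2)\d\sigma\le\frac23(\mathsf e+\mathsf e_*)^2$. Multiplying the equation by $\mathsf e^2\,{\rm sign}(y_t)$, we get
\begin{align*}
\frac{\rm d}{{\rm d}t}\|y_t\|_{(4)}&\le\iint|v-v_*|\,|y_t(v)|f_t(v_*)\Bigl[\tfrac23(\mathsf e+\mathsf e_*)^2+\mathsf e_*^2-\mathsf e^2\Bigr]+\frac CN\\
&\le-c\|y_t\|_{(4)}+C\|y_t\|_{(3)}+\frac CN .
\end{align*}
Hence $\|y_t\|_{(4)}\le C/N+C\sup_{s\le t}\|y_s\|_{(3)}$. On the other hand, $\|f_t-M\|_{(4)}\le Ce^{-ct}$ by (F1) and (F3). So Duhamel's formula for $\mathcal L$ and \eqref{gmm} give
\[ \|y_t\|_{(3)}\le\frac CN+C\int_0^te^{-cs}\|y_s\|_{(4)}\d s .\]
Gronwall's lemma concludes the proof.
\end{proof}

\appendix

\section{A uniform local central limit theorem}

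Estimates of the following kind appear in \cite{CCLLV,Car}. We include a proof because we need them uniformly along the solution.

Let $f$ be any normalized density with $ce^{-a_0|v|^2}\le f\le Ce^{-b_0|v|^2}$. Put $z(v)=(v,|v|^2-3/2)\in\R^4$. Let $q_n=q_n^f$ be the density of $\sum_{i\le n}z(v_i)$ under $f^{\otimes n}$, defined pointwise by integration over the level sets.

\begin{Lem}\label{lclt}
With constants depending only on the above bounds on $f$, we have for $n\ge2$
\[ q_n\le Cn^{-2},\qquad q_n(0)\ge cn^{-2},\qquad|q_n(z)-q_n(0)|\le Cn^{-3}(1+|z|^2).\]
\end{Lem}

\begin{proof}
For bounded $n$, this follows by comparison with the explicit Maxwellian case. In particular $q_2$ is bounded. So $q_n=q_2*q_{n-2}$ is continuous for $n\ge4$, and the characteristic function $\varphi$ of $z(v)$ satisfies $\int|\varphi|^4\le C$.

The density $f$ dominates a fixed multiple of a fixed Maxwellian. Hence the covariance matrix $\Gamma$ of $z(v)$ is uniformly positive definite, and $|\varphi(k)|\le\exp(-c\min\{|k|^2,1\})$. It follows that $\int_{|k|>1}|\varphi|^n\le Ce^{-cn}$. The third moments are bounded, so
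\[ \bigl|\varphi(k)^n-e^{-nk\cdot\Gamma k/2}\bigr|\le Cn|k|^3e^{-cn|k|^2}\qquad(|k|\le1).\]
Let $\gamma_n$ be the centered Gaussian density with covariance $n\Gamma$. Fourier inversion gives $|q_n-\gamma_n|\le Cn^{-5/2}$, which proves the first two bounds. Using $|e^{-ik\cdot z}-1|\le|k||z|$, it also gives
\[ |(q_n-\gamma_n)(z)-(q_n-\gamma_n)(0)|\le Cn^{-3}|z|+Ce^{-cn}.\]
Since $|\gamma_n(z)-\gamma_n(0)|\le Cn^{-3}|z|^2$, the third bound follows.
\end{proof}

In the conditioned setting, with $f=f_t$, we have
\[ Z_t=\frac{q_N^f(0)}{q_N^M(0)},\qquad P_k\Pi_t=f^{\otimes k}\ \frac{q_{N-k}\bigl(-\sum_{i\le k}z(v_i)\bigr)}{q_N(0)} .\]
So Lemma~\ref{lclt} proves \eqref{cond}. For $k=1$, it shows that $P_1\Pi_t/f_t$ equals a constant up to an error $O((1+|v|^4)/N)$. Integrating against $f_t$ shows that this constant is $1+O(1/N)$. Therefore
\begin{equation}\label{first}
|P_1\Pi_t-f_t|\le\frac CN\,(1+|v|^4)\,f_t .
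\end{equation}

\end{document}
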